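\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\begin{document}

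\title{The mass of the quantum kink in the $\phi^4_2$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional $\phi^4$ quantum field theory in its two-phase region. Dashen, Hasslacher and Neveu (1974) predicted that the mass of its soliton equals the classical energy of the kink plus $\frac1{4\sqrt3}-\frac3{2\pi}$ times the meson mass, up to an error that vanishes with the coupling. We prove this formula, with the soliton mass defined by antiperiodic boundary conditions and the infinite volume limit taken at fixed coupling. We also show that this mass equals the surface tension and the exponential rate of tunnelling between the two vacua.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the quantum field theory in one space dimension with formal Hamiltonian
\begin{equation}\label{Ham}
H=\int \wick{\tfrac12\pi^2+\tfrac12(\partial_x\phi)^2+U(\phi)}\,dx,
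\qquad U(\phi)=\frac{W(g\phi)}{g^2},\qquad W(u)=\frac{(u^2-1)^2}{8}.
\end{equation}
Here $g>0$ is a small coupling constant. Small oscillations around the minima $\pm1/g$, the mesons, have mass $1$, and the colons denote Wick ordering with respect to this mass. The classical field equation has the static solution $Q/g$, where
\[
Q(x)=\tanh(x/2)
\]
is the \emph{kink}. It joins the two minima and has energy $2/(3g^2)$. By summing the zero-point energies of the oscillations around the kink in a large box, Dashen, Hasslacher and Neveu \cite{DHN} predicted that the mass of the corresponding quantum particle is
\begin{equation}\label{DHN}
M_*(g)=\frac{2}{3g^2}+M_1,\qquad M_1=\frac1{4\sqrt3}-\frac3{2\pi},
\end{equation}
up to an error that vanishes as $g\to0$. Their computation is the basic example in the quantum theory of solitons.

Our goal is to prove \eqref{DHN}. Let $H_+(L)$ and $H_-(L)$ be the Hamiltonian \eqref{Ham} on a circle of length $L$, with periodic and antiperiodic boundary conditions respectively, and let $E_\pm(L)$ be their ground state energies. The antiperiodic condition forces a kink into the system. Let $\gamma(L)$ be the difference between the lowest odd and the lowest even eigenvalue of $H_+(L)$, where parity refers to $\phi\mapsto-\phi$. Finally, put
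\[
\rho(L,T)=\frac{\Tr e^{-TH_-(L)}}{\Tr e^{-TH_+(L)}}.
\]

\begin{theorem}\label{thm:main}
There exist $g_0,c>0$ such that the following statements hold for $0<g<g_0$.
\begin{itemize}
\item[(i)] \textup{(kink mass)} The limit $M(g)=\lim_{L\to\infty}\big(E_-(L)-E_+(L)\big)$ exists, and
\[
\Big|M(g)-\frac{2}{3g^2}-\Big(\frac1{4\sqrt3}-\frac3{2\pi}\Big)\Big|\le g^c .
\]
\item[(ii)] \textup{(surface tension)} $\lim_{L\to\infty}-\frac1L\log\rho(L,L)=M(g)$.
\item[(iii)] \textup{(tunnelling)} $\lim_{L\to\infty}-\frac1L\log\gamma(L)=M(g)$.
\end{itemize}
\end{theorem}

The difficulty lies in the order of the limits. The semiclassical computation sends $g\to0$ first. It neglects terms of size $g^2L$ in both energies, and these diverge as $L\to\infty$ at fixed $g$.

The rigorous study of the problem began soon after \cite{DHN}. Glimm, Jaffe and Spencer \cite{GJS} proved that there are two phases for small $g$, and Fr\"ohlich \cite{Fr} constructed soliton sectors. The closest earlier result is due to Bellissard, Fr\"ohlich and Gidas \cite{BFG}. They bounded the mass gap of these sectors from below by a surface tension, and showed that it is of order $g^{-2}$. Semiclassical limits with a fixed spatial cutoff were obtained by Arai \cite{Arai} and Aida \cite{Aida}. Stuart \cite{St} derived the mass shift $M_1$ from a semiclassical limit of the dynamics around the kink, with an infrared cutoff on the interaction. We know of no earlier proof of either coefficient in \eqref{DHN} in infinite volume.

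Twisted boundary conditions are a standard way to define the mass of a soliton \cite{GJK}, and relations of the type (ii) and (iii) are widely used in physics \cite{Mu,RV}. We do not prove that $M(g)$ is the mass gap of the sector constructed in \cite{Fr}. Nor do we obtain the expected error exponent $c=2$.

Our method comes from the work of Tolomeo and Weber \cite{TW} on Gibbs measures for the focusing Schr\"odinger equation. They let the torus grow as the coupling decreases, and use the Bou\'e--Dupuis formula to treat the Gaussian field as a perturbation of a deterministic variational problem, whose optimiser is a soliton. We apply this idea on a torus of length about $g^{-2}$, which corresponds to their critical scaling. We then show that tori of this size already determine the infinite volume limit.

\subsection{Construction of the model and variational formulation}
Let $\cC$ be the Green function of $1-\Delta$ on $\R^2$. For $L,T>0$ and $a,b\in\{+,-\}$, let $\mu_{ab}$ be the centred Gaussian measure on real distributions with covariance
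\[
\cC_{ab}(z)=\sum_{j,m\in\Z}a^jb^m\,\cC\big(z+(jL,mT)\big).
\]
Its samples satisfy $\phi(x+L,t)=a\phi(x,t)$ and $\phi(x,t+T)=b\phi(x,t)$. Unless stated otherwise, Wick powers are taken with respect to $\cC$, so that the counterterms do not depend on $L,T,a,b$. With $\Lambda=[0,L)\times[0,T)$, define
\[
V(\phi)=\int_\Lambda\wick{U(\phi)-\tfrac12\phi^2},\qquad
Z_{ab}(L,T)=Z^0_{ab}(L,T)\int e^{-V}d\mu_{ab},
\]
where the free partition function is given by
\begin{equation}\label{Z0}
\log Z^0_{ab}(L,T)=\frac{LT}{8\pi}\sum_{(j,m)\ne(0,0)}a^jb^m\int_0^\infty \exp\Big(-s-\frac{j^2L^2+m^2T^2}{4s}\Big)\frac{ds}{s^2}.
\end{equation}
By Nelson's estimate \cite{Si}, $0<Z_{ab}<\infty$. Exchanging the two coordinates gives
\begin{equation}\label{sym}
Z_{ab}(L,T)=Z_{ba}(T,L).
\end{equation}

The terms with $m=0$ in \eqref{Z0} add up to $-Te_a(L)$, where the Casimir energy $e_a(L)$ is exponentially small in $L$. The operator $H_a(L)$ is the closure of
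\[
d\Gamma\big(\sqrt{1-\partial_x^2}\big)+e_a(L)+\int_0^L\wick{U(\phi)-\tfrac12\phi^2}\,dx
\]
on the Fock space with boundary condition $a$. It commutes with the unitary involution $\cP$ that implements $\phi\mapsto-\phi$. We use the following classical result.

\begin{theorem}[\cite{HK,Arai,Ja}]\label{thm:trace}
The operator $H_a(L)$ is self-adjoint and bounded below, $e^{-TH_a(L)}$ is of trace class, and
\[
Z_{a+}(L,T)=\Tr e^{-TH_a(L)},\qquad Z_{a-}(L,T)=\Tr \cP e^{-TH_a(L)}.
\]
\end{theorem}

The usual proof is insensitive to the signs. If the interaction involves finitely many spatial modes, the identities are the Feynman--Kac formula with Mehler's kernel evaluated at $(\phi,b\phi)$. When this cutoff is removed, the functional integrals converge by Nelson's estimate. The semigroups converge in norm and have bounded traces for every $T$, so they converge in trace norm.

In particular $\rho=Z_{-+}/Z_{++}$. We estimate these integrals through the following consequence of the Bou\'e--Dupuis formula \cite{BD}, which was brought into constructive field theory by Barashkov and Gubinelli \cite{BG}:
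\begin{equation}\label{BDintro}
\log\E\, e^{F(\phi)}\le\E\sup_{h\in H^1}\Big(F(\phi+h)-\frac12\|h\|_{H^1}^2\Big).
\end{equation}
If we take $F=-V$, substitute $h=u/g$ and ignore $\phi$, the right-hand side becomes $-g^{-2}\inf\cE$, where
\[
\cE(u)=\int_\Lambda\frac12|\nabla u|^2+W(u).
\]

\subsection{Thin tori: concentration around a single kink}
Throughout the paper,
\[
\ell=\log^2(1/g).
\]
Consider any sequence $g\to0$, and sides $L,T$ depending on $g$. We call the torus \emph{admissible} if
\[
\ell\le T\le g^{-o(1)},\qquad \ell\le L\le g^{-2-o(1)},
\]
and \emph{long} if it is admissible and $L\ge g^{-2}$.

\begin{theorem}[Thin tori]\label{thm:thin}
The following statements hold as $g\to0$.
\begin{itemize}
\item[(i)] If $L,T\in\{\ell,2\ell\}$, then $Z_{++}(L,T)\to2$ and $Z_{-+}(L,T)\to0$.
\item[(ii)] If the torus is long, then $\log\rho(L,T)=-TM_*(g)+O(\log(1/g))$.
\end{itemize}
\end{theorem}

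On a long torus the volume is at least comparable with the action $2T/(3g^2)$ of the kink, and two problems arise.

First, the drift in \eqref{BDintro} can follow the sign of the long waves of $\phi$, and gain as much as a kink costs. We therefore integrate out about $g^{-1}$ Fourier modes by hand, and control the others by the Modica--Mortola inequality. This gives concentration around the translates of the kink. For related concentration results for one-dimensional fields, see \cite{OWW,SSS}.

Second, the anharmonic part of the action is not small. Following the plan of \cite[Section 5]{TW}, we remove it from a window around the kink, and show that what remains is almost independent of the field near the kink. It then cancels in the ratio $\rho$.

\subsection{From thin tori to infinite volume}
By \eqref{sym}, the ratio $\rho(L,T)$ can be computed with the transfer operator in either direction. For $L$ much larger than $T$, but not exponentially larger, we show that
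\begin{equation}\label{twoways}
\Tr e^{-T(H_-(L)-E_+(L))}\sim\rho(L,T)\sim L\gamma(T),
\end{equation}
up to constant factors. The right-hand side allows us to change $L$. The left-hand side is log-convex in $T$, which allows us to double $T$. The errors made in alternating these two steps are summable.

To prove \eqref{twoways} we must control the excited states at all scales. We do this with a finite-size criterion in which the weight of the excited states is squared each time the torus is doubled (Lemma \ref{lem:doubling}), so that no cluster expansion is needed. We do not claim this device as new. Inequalities between twisted partition functions of tori go back to Tomboulis and Yaffe \cite{TY}. We associate the squaring argument with recent work on mass gaps of lattice models such as \cite{OAI}, although we have not been able to check this attribution. A full proof is included.

\subsection{Structure of the paper}
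Section 2 fixes the notation and proves a stability estimate for $\cE$. Section 3 establishes concentration around the minimisers. Section 4 treats the fluctuations and ends with the proof of Theorem \ref{thm:thin}. Section 5 deduces Theorem \ref{thm:main}. Appendix A contains the precise form of \eqref{BDintro}, and Appendix B collects estimates for the free field.

\section{Preliminaries}

We write $A\les B$ if $A\le CB$ with $C$ independent of $g,L,T$, and $A\sim B$ if $A\les B\les A$. We write $A\lea B$ if $A\le g^{-o(1)}B$. A quantity is $O(g^\infty)$ if it vanishes faster than every power of $g$, as $e^{-c\ell}$ does. It is \emph{negligible} if it is at most $\exp(-g^{-c})$ in absolute value, for some $c>0$. All statements are for sufficiently small $g$.

In Sections 2--4 and Appendix B the torus is admissible and $b=+$. We write $\mu_a=\mu_{a+}$. Then
\begin{equation}\label{small}
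|\Lambda|\lea g^{-2},\qquad \log Z^0_{a+}=O(g^\infty),\qquad (\cC_{a+}-\cC)(0)=O(g^\infty).
\end{equation}
Norms and pairings $\jb{\cdot,\cdot}$ are taken over $\Lambda$, and $\|\cdot\|_p$ is the norm of $L^p(\Lambda)$. The space $H^1$ carries the boundary condition of the field. A distribution is only paired with functions that have the same boundary condition as itself.

We measure distances in the norm
\[
\|F\|_*=\sup\big\{\jb{F,f}:\|f\|_{W^{1,1}}\le1\big\},\qquad \|f\|_{W^{1,1}}=\|f\|_1+\|\nabla f\|_1 .
\]
Clearly $\|F\|_*\le\|F\|_\infty$, and Sobolev's inequality gives $\|F\|_*\les\|F\|_2$. For $h\in H^1$ we have $\|h^3\|_{W^{1,1}}^2\les\|h\|_4^4\|h\|_{H^1}^2$ and $\|h\|_4^4\le\|h\|_*\|h^3\|_{W^{1,1}}$. Hence
\begin{equation}\label{cubic}
\|h^3\|_{W^{1,1}}\les\|h\|_*\|h\|_{H^1}^2.
\end{equation}

\subsection{Wick powers}
Let $\Pi$ be the projection on the Fourier modes of frequency at most $g$. These modes do not depend on $t$, so $\Pi$ has rank at most $1+gL\lea g^{-1}$. Let $Y$ be either $\phi$ or $(1-\Pi)\phi$, where $\phi$ has law $\mu_a$. Let $\cN=\cN(Y)$ be the smallest number such that
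\begin{equation}\label{Ndef}
|\jb{\wick{Y^n},f}|\le\cN\,\|f\|_1^{1/2}\|f\|_{W^{1,1}}^{1/2}\qquad\text{for all $f$ and }1\le n\le4.
\end{equation}
In particular $\|Y\|_*\le\cN$. By Proposition \ref{prop:GFF}, every fixed moment of $\cN$ is $\lea1$.

For $h\in H^1$ and $0\le j\le3$, put $S(h)=1+\|h\|_4^4+\|\nabla h\|_2^2$. H\"older's inequality gives $\|h^j\|_1\le|\Lambda|S(h)^{3/4}$ and $\|h^j\|_{W^{1,1}}\les|\Lambda|S(h)$. Therefore
\begin{equation}\label{crude}
|\jb{\wick{Y^n},fh^j}|\les\|f\|_{W^{1,\infty}}|\Lambda|\,\cN\,S(h)^{7/8}.
\end{equation}

We define Wick powers as limits along a dyadic sequence of mollifiers, and as zero where the limit does not exist. Almost surely, the binomial formula for $\wick{(Y+h)^n}$ then holds for all $h\in H^1$ simultaneously. With $u=gh$ it gives
\begin{equation}\label{expand}
V(Y+h)+\tfrac12\|h\|_{H^1}^2=g^{-2}\cE(u)+\cR(u,Y),
\end{equation}
where
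\begin{equation}\label{Rdef}
\cR(u,Y)=\frac1{2g}\jb{u^3-3u,Y}+\frac34\jb{u^2-1,\wick{Y^2}}+\frac g2\jb{u,\wick{Y^3}}+\frac{g^2}8\jb{1,\wick{Y^4}}.
\end{equation}

\subsection{The deterministic variational problem}
On a long torus we use a truncated kink. Let $\chi$ be an even smooth function, nonincreasing in $|x|$, equal to $1$ for $|x|\le\ell-1$ and to $0$ for $|x|\ge\ell$, with derivatives bounded uniformly in $g$. Set
\[
q(x)=\chi(x)Q(x)+(1-\chi(x))\operatorname{sgn}(x)\qquad(|x|\le L/2),
\]
and extend $q$ antiperiodically. Then $q=1$ on $[\ell,L-\ell]$. Since $Q'=\frac12(1-Q^2)$ and $Q''=W'(Q)$,
\begin{equation}\label{qprop}
\cE(q)=\tfrac23T+O(g^\infty),\qquad \|W'(q)-\Delta q\|_2=O(g^\infty).
\end{equation}
Write $q_y=q(\cdot-y)$, and define
\[
\cM_+=\{1,-1\},\quad\sigma_+=0,\qquad\cM_-=\{q_y:y\in\R/2L\Z\},\quad\sigma_-=\tfrac23 .
\]

\begin{lemma}\label{lem:stab}
Let $u\in H^1$.
\begin{enumerate}
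\item If $a=-$, then $\cE(u)\ge T(\frac23-C/L)$.
\item Suppose that $a=+$, or that $a=-$ and the torus is long. If $\cE(u)\le\sigma_aT+g^{1/4}$, then $\dist_*(u,\cM_a)\le g^{1/9}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a function $v$ of $x$ alone, let $\cE_1(v)=\int_0^L\frac12(v')^2+W(v)$. Suppose that $v$ is antiperiodic and $\cE_1(v)\le1$. Then $v$ vanishes at some point $y$, and hence at $y+L$. There is $x_*\in(y,y+L)$ with $W(v(x_*))\le1/L$. After shifting $y$ and $x_*$ by $L$ if necessary, we have $|v(x_*)-1|\les L^{-1/2}$.

Put $f=v'-\frac12(1-v^2)$ on $(y,x_*)$ and $f=v'+\frac12(1-v^2)$ on $(x_*,y+L)$. Bogomolny's completion of the square gives
\begin{equation}\label{bog}
\cE_1(v)=v(x_*)-\tfrac13v(x_*)^3+\tfrac12\|f\|_{L^2}^2=\tfrac23+\tfrac12\|f\|_{L^2}^2+O(1/L).
\end{equation}
Thus every antiperiodic $v$ satisfies $\cE_1(v)\ge\frac23-C/L$. Integrating in $t$ proves (1).

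We next claim that, in the setting of (2),
\begin{equation}\label{1dstab}
\cE_1(v)\le\sigma_a+g^{1/4}\quad\Longrightarrow\quad\dist_{L^\infty}(v,\cM_a)\les g^{1/8}.
\end{equation}
For $a=+$, the function $1-|v|$ is $O(g^{1/8})$ in $H^1(0,L)$, and hence in $L^\infty$. So $v$ does not change sign, and \eqref{1dstab} follows.

For $a=-$, \eqref{bog} gives $\|f\|_{L^2}\les g^{1/8}$. On $(y,x_*)$ the function $r=v-Q(\cdot-y)$ solves
\[
r'=-\big(Q(\cdot-y)+r/2\big)r+f,\qquad r(y)=0 .
\]
Since $1-Q$ is integrable on $(0,\infty)$, as long as $|r|\le1$ we have
\[
|r(x)|\les\int_y^xe^{-(x-s)/2}|f(s)|\,ds\les g^{1/8}.
\]
By continuity this holds on all of $[y,x_*]$. In the same way, $v(x)=Q(y+L-x)+O(g^{1/8})$ on $[x_*,y+L]$. Both profiles are monotone, and both equal $1+O(g^{1/8})$ at $x_*$. So $v$ is within $O(g^{1/8})$ of their minimum, which is $q_y+O(g^\infty)$. This proves \eqref{1dstab}.

Finally, let $u$ be as in (2). The lower bound on $\cE_1$ gives $\|\partial_tu\|_2^2\les g^{1/4}$, and some slice $v=u(\cdot,t_0)$ satisfies the hypothesis of \eqref{1dstab}. Since $\|u-v\|_2\le T\|\partial_tu\|_2$, we obtain $\dist_*(u,\cM_a)\les Tg^{1/8}$, which is $o(g^{1/9})$.
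\end{proof}

\section{Concentration around the minimisers}

In this section $\phi$ has law $\mu_a$. We first bound the weight of an arbitrary set of fields by the least energy found near it.

\begin{proposition}\label{prop:upper}
Let $\cA$ be a Borel set of distributions and let $0\le I\le T$. Suppose that $\cE(u)\ge I$ for every $u\in H^1$ with $\dist_*(u,\cA)\le g^{1/2}$. Then
\[
\E\big[e^{-V(\phi)}\1_\cA(g\phi)\big]\le\exp\big(-g^{-2}I+g^{-5/3}\big).
\]
\end{proposition}

\begin{proof}
Write $\phi=v+Y$, where $v=\Pi\phi$ and $Y=(1-\Pi)\phi$ are independent. With respect to the Lebesgue measure induced by the $L^2$ norm, the density of $v$ is at most $\exp(-\frac12\|v\|_{H^1}^2)$. We have $Y=\operatorname{div}\Xi$ with $\Xi=\nabla\Delta^{-1}Y$. By Proposition \ref{prop:GFF} and Markov's inequality, the event
\[
\mathcal G=\{\cN\le g^{-1/20},\ \|\Xi\|_\infty\le g^{-11/20}\}
\]
has probability $1-O(g^\infty)$.

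We begin by estimating $\cR$. The Modica--Mortola inequality
\[
\tfrac12\|\nabla(u^3-3u)\|_1=3\int_\Lambda\sqrt{2W(u)}\,|\nabla u|\le3\cE(u)
\]
bounds the first term of \eqref{Rdef} by $3g^{-1}\|\Xi\|_\infty\cE(u)$. From $\|u^2-1\|_2^2+\|\nabla u\|_2^2\les\cE(u)$ and $\|u\|_2^2\les|\Lambda|+\cE(u)$ we get
\[
\|u^2-1\|_{W^{1,1}}\les|\Lambda|^{1/2}(1+\cE(u)),\qquad\|u\|_{W^{1,1}}\les|\Lambda|(1+\cE(u)).
\]
So the other three terms are $\lea g^{-1}\cN(1+\cE(u))$. Consequently,
\begin{equation}\label{Rgood}
|\cR(u,Y)|+\cE(u)+3\le g^{-8/5}(1+\cE(u))\qquad\text{on }\mathcal G.
\end{equation}
Moreover $S(u)\les|\Lambda|+\cE(u)$, so \eqref{crude} shows that almost surely
\begin{equation}\label{Rbad}
|\cR(u,Y)|\le g^{-C}\cN(1+\cE(u))^{7/8}.
\end{equation}
We also need the following consequence of Jensen's inequality and $(s-1)^2/8\ge s-3$:
\begin{equation}\label{L2E}
|\Lambda|^{-1}\|u\|_2^2\le\cE(u)+3 .
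\end{equation}

Now fix $v$, and consider the nonnegative functional
\[
F(Y)=\1_\cA(gY+gv)\Big(g^{-2}I+\frac{g^2\|v\|_2^2}{|\Lambda|}-V(Y+v)-\frac12\|v\|_{H^1}^2\Big)_+ .
\]
Let $h\in(1-\Pi)H^1$ and $u=g(v+h)$. Since $v$ and $h$ are orthogonal in $L^2$ and in $H^1$, \eqref{expand} and \eqref{L2E} give
\[
F(Y+h)-\tfrac12\|h\|_{H^1}^2\le\1_\cA(gY+u)\Big(g^{-2}(I-\cE(u))+|\cR(u,Y)|+\cE(u)+3\Big)_+ .
\]
On $\mathcal G$ we have $\|gY\|_*\le g^{1/2}$, so the indicator forces $\cE(u)\ge I$. By \eqref{Rgood}, the right-hand side is then at most $g^{-8/5}(1+T)$. On $\mathcal G^c$ it is at most $g^{-C}(1+\cN)^8$, by \eqref{Rbad} and Young's inequality. Proposition \ref{prop:BD} and the Cauchy--Schwarz inequality therefore give
\[
\log\E\,e^{F(Y)}\le g^{-8/5}(1+T)+O(g^\infty)\le 2Tg^{-8/5},
\]
uniformly in $v$. Integrating over $v$, we conclude that
\[
\E\big[e^{-V(\phi)}\1_\cA(g\phi)\big]\le\exp\big(-g^{-2}I+2Tg^{-8/5}\big)\int e^{-g^2\|v\|_2^2/|\Lambda|}\,dv .
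\]
The logarithm of the last integral is $\frac12\operatorname{rank}(\Pi)\log(\pi|\Lambda|g^{-2})\lea g^{-1}$.
\end{proof}

\begin{corollary}\label{cor:conc}
Suppose that $a=+$, or that $a=-$ and the torus is long. Then
\[
e^{\sigma_aT/g^2}\,\E\big[e^{-V(\phi)}\1_{\{\dist_*(g\phi,\cM_a)>g^{1/10}\}}\big]
\]
is negligible.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:stab} (2), we may take $I=\sigma_aT+g^{1/4}$ in Proposition \ref{prop:upper}.
\end{proof}

\section{Fluctuations around the minimisers}

We realise both free fields on one probability space. Let $\xi$ be a white noise on $\Lambda$, and let $\xi_a$ be its extension to $\R^2$ with boundary condition $a$. Let $k(z)=e^{-|z|}/(2\pi|z|)$ be the kernel of $(1-\Delta)^{-1/2}$. Then $\psi_a=k*\xi_a$ has law $\mu_a$. Every statement involving $\psi_-$ assumes that the torus is long.

The anharmonic parts of the action around $1/g$ and around $q/g$ are
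\begin{align*}
R_+&=\frac g2\jb{1,\wick{\psi_+^3}}+\frac{g^2}8\jb{1,\wick{\psi_+^4}},\\
R_-&=\frac g2\jb{q,\wick{\psi_-^3}}+\frac{g^2}8\jb{1,\wick{\psi_-^4}}+\frac1g\jb{W'(q)-\Delta q,\psi_-}.
\end{align*}
By \eqref{var} and \eqref{qprop},
\begin{equation}\label{RL2}
\|R_a\|_{L^2(\P)}\les g|\Lambda|^{1/2}\lea1.
\end{equation}

Let $w=\frac32(1-q^2)=1-W''(q)$, which vanishes for $\ell\le|x|\le L/2$. Let $p$ be the antiperiodic function equal to $w^2$ for $|x|\le L/2$. Define
\[
\zeta(\psi)=\frac{\jb{p,\psi}}{\|w^{3/2}\|_2},\qquad X=\frac12\jb{w,\wick{\psi_-^2}}-\frac12\zeta(\psi_-)^2 .
\]
The last term pins the position of the kink. Finally, set
\[
\Omega_a=\{\|g\psi_a\|_*\le g^{1/20}\},\qquad J_+=\E[e^{-R_+}\1_{\Omega_+}],\qquad J_-=\E[e^{X-R_-}\1_{\Omega_-}].
\]
Since $\E\|\psi_a\|_*\lea1$ and $\|\cdot\|_*\les\|\cdot\|_{H^1}$, Gaussian concentration gives
\begin{equation}\label{Omega}
\P(\Omega_a^c)\le\exp(-g^{-1}).
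\end{equation}

Our first lemma reduces the partition functions to $J_\pm$.

\begin{lemma}\label{lem:reduce}
Up to negligible additive errors,
\[
\int e^{-V}d\mu_+=2J_+,\qquad J_-\les e^{2T/(3g^2)}\int e^{-V}d\mu_-\les Lg^{-2}J_- .
\]
\end{lemma}

\begin{proof}
By the Cameron--Martin theorem and \eqref{expand}, for every measurable $\Theta\ge0$,
\begin{equation}\label{CM}
\int e^{-V(\phi)}\Theta(\phi-q/g)\,d\mu_-=e^{-\cE(q)/g^2}\,\E\big[e^{X+\zeta(\psi_-)^2/2-R_-}\Theta(\psi_-)\big].
\end{equation}
In the same way, $\int e^{-V(\phi)}\Theta(\phi-1/g)\,d\mu_+=\E[e^{-R_+}\Theta(\psi_+)]$. The balls of radius $g^{1/20}$ around $1$ and $-1$ are disjoint and have equal weight, so the first claim follows from Corollary \ref{cor:conc}. The lower bound in the second claim follows from \eqref{CM} and \eqref{qprop}.

For the upper bound, suppose that $\|g\phi-q_{y_0}\|_*\le g^{1/10}$ for some $y_0$. Since $\jb{q,p}=0$,
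\[
f(y):=\jb{g\phi-q_y,p(\cdot-y)}=\jb{g\phi,p(\cdot-y)}=\jb{q_{y_0},p(\cdot-y)}+O(Tg^{1/10}).
\]
The last pairing vanishes at $y=y_0$, and its derivative is $\gtrsim T$ for $|y-y_0|\le1$. So $f$ has a zero within $O(g^{1/10})$ of $y_0$. Also $|f'|\le\|g\phi\|_*\|\partial_xp\|_{W^{1,1}}\les T$.

Fix a grid of $\lceil2Lg^{-2}\rceil$ equally spaced points in $\R/2L\Z$. The grid point $y$ closest to this zero satisfies
\[
\|g\phi-q_y\|_*\le g^{1/20},\qquad|f(y)|\le g\|w^{3/2}\|_2 .
\]
By translation invariance, the weight of the event in this display does not depend on $y$. For $y=0$ it is given by \eqref{CM} with $\Theta(\psi_-)=\1_{\Omega_-}\1_{\{|\zeta(\psi_-)|\le1\}}$, so it is at most $e^{1/2-\cE(q)/g^2}J_-$. We sum over the grid, and use Corollary \ref{cor:conc} for the remaining fields.
\end{proof}

The second application of the variational formula shows that, near a minimiser, a drift gains very little from the anharmonic terms. It is the counterpart of \cite[Lemmas 5.1 and 5.2]{TW}.

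\begin{lemma}\label{lem:weak}
If $1\le\beta\lea1$, then $\log\E[e^{-\beta R_a}\1_{\Omega_a}]\lea1$.
\end{lemma}

\begin{proof}
We regard $R_a$ and $\1_{\Omega_a}$ as functions of $Y=\psi_a$, and apply Proposition \ref{prop:BD} to $F=(-\beta R_a)_+\1_{\Omega_a}$. Only drifts with $Y+h\in\Omega_a$ matter.

Suppose first that $\cN\le g^{-1/20}$, so that $\|gh\|_*\le2g^{1/20}$. Expand $R_a(Y+h)$ in powers of $h$, and use \eqref{Ndef}, \eqref{cubic} and \eqref{qprop}. The terms of degree one, two and three are bounded by constant multiples of
\[
(1+g|\Lambda|^{1/2}\cN)\|h\|_{H^1},\qquad g\cN\|h\|_{H^1}^2,\qquad(g+g^2\cN)\|h\|_*\|h\|_{H^1}^2,
\]
and the term of degree four is nonnegative. The last two expressions are $\les g^{1/20}\|h\|_{H^1}^2$. Since $\beta g^{1/20}\to0$, we obtain
\[
F(Y+h)-\tfrac12\|h\|_{H^1}^2\le\beta|R_a(Y)|+C\beta^2(1+g^2|\Lambda|\cN^2).
\]
By \eqref{RL2}, the right-hand side has expectation $\lea1$.

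For arbitrary $\cN$, \eqref{crude} gives
\[
R_a(Y+h)\ge\tfrac18g^2\|h\|_4^4-g^{-C}(1+\cN)S(h)^{7/8}.
\]
Hence $F(Y+h)-\frac12\|h\|_{H^1}^2\le g^{-C}(1+\cN)^8$ by Young's inequality. The event $\{\cN>g^{-1/20}\}$ has probability $O(g^\infty)$, so it contributes $O(g^\infty)$.
\end{proof}

The constant $M_1$ comes from the Gaussian integral of $X$. This is the computation of \cite{DHN} in Euclidean form.

\begin{lemma}\label{lem:det}
We have
\[
\log\E\,e^X=-TM_1+O(\log T).
\]
Moreover $\|X\|_{L^2(\P)}\lea1$, and there is $c_1>0$ such that $\log\E\,e^{\alpha X}\lea1$ for $1\le\alpha\le1+c_1T^{-2}$.
\end{lemma}

\begin{proof}
On the strip $|x|\le\ell$, the field $w^{1/2}\psi_-$ has covariance operator $B=w^{1/2}(1-\Delta)^{-1}w^{1/2}$. The Fourier transform in $t$ decomposes $B$ into operators $B_\omega$, $\omega\in\frac{2\pi}T\Z$, with kernels
\[
w(x)^{1/2}\sum_{j\in\Z}(-1)^j\frac{e^{-\kappa|x-x'+jL|}}{2\kappa}\,w(x')^{1/2},\qquad\kappa=\sqrt{1+\omega^2}.
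\]
We extend these by zero to operators on $L^2(\R)$. Let $B^\infty_\omega$ be obtained by keeping only $j=0$ and replacing $w$ by $w_\infty=3Q'=\frac32\sech^2(x/2)$. In the Hilbert--Schmidt norm,
\begin{equation}\label{HS}
\|B_\omega^\infty\|_{HS}\les\kappa^{-1},\qquad\|B_\omega-B_\omega^\infty\|_{HS}=\kappa^{-1}O(g^\infty).
\end{equation}

For $\nu>0$, the negative eigenvalues of the P\"oschl--Teller operator $-\partial_s^2-\nu(\nu+1)\sech^2s$ are $-(\nu-n)^2$, for integers $0\le n<\nu$. Substituting $s=x/2$, we see that the eigenvalues of $B^\infty_\omega$ are
\[
\lambda_n=\frac6{(2\kappa+n)(2\kappa+n+1)},\qquad n\ge0 .
\]
For $\omega\ne0$ they are at most $1/\kappa\le1-cT^{-2}$. For $\omega=0$ we have $\lambda_0=1$, with eigenfunction $w_\infty^{3/2}$, and $\lambda_1=\frac12$.

Let $P$ be the orthogonal projection on the complement of $w^{3/2}$. It affects only the block $\omega=0$, and $\|PB_0P\|=\frac12+o(1)$. Up to an additive constant of size $O(1)$, the variable $2X$ is the centred square norm of $Pw^{1/2}\psi_-$. Hence $\|X\|_{L^2(\P)}\les1+\|B\|_{HS}\les T^{1/2}$. For $c_1$ small and $\alpha$ as in the statement, diagonalising $PBP$ gives
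\[
\log\E\,e^{\alpha X}=-\tfrac12\log\det\nolimits_2(1-\alpha PBP)+O(1).
\]
Here $\det_2(1-A)=\prod(1-\lambda)e^\lambda$, the product being over the eigenvalues of $A$.

The derivative of $\log\det_2(1-A)$ in the direction $A'$ is $-\Tr[A(1-A)^{-1}A']$. When $1-A\ge cT^{-2}$, its absolute value is $\les T^2\|A\|_{HS}\|A'\|_{HS}$. This gives $\log\E\,e^{\alpha X}\les T^3$. Together with \eqref{HS}, it also gives
\[
\log\E\,e^X=-\frac12\sum_{\omega\ne0}\log D(\omega)+O(1),
\]
where the product defining $D(\omega)=\det_2(1-B^\infty_\omega)$ telescopes to
\[
D(\omega)=\frac{(\kappa-1)(\kappa-\frac12)}{(\kappa+1)(\kappa+\frac12)}\,e^{3/\kappa}.
\]
The function $-\log D$ is positive and decreasing in $|\omega|$, with a logarithmic singularity at $0$. So the sum equals $\frac T{2\pi}\int_\R\log D+O(\log T)$.

To compute the integral, put
\[
K(r)=\int_\R\Big(\log\frac{\kappa-r}{\kappa+r}+\frac{2r}\kappa\Big)d\omega\qquad(0\le r\le1).
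\]
With $\omega=\sinh s$,
\[
K'(r)=-2r^2\int_\R\frac{ds}{\cosh^2s-r^2}=-\frac{4r\arcsin r}{\sqrt{1-r^2}}.
\]
Thus $K(r)=-4r+4\sqrt{1-r^2}\arcsin r$, and
\[
\frac1{4\pi}\int_\R\log D=\frac{K(1)+K(\frac12)}{4\pi}=\frac{-6+\pi/\sqrt3}{4\pi}=M_1.\qedhere
\]
\end{proof}

The following lemma lets us change the exponent by a polynomially small amount. It plays the role of the H\"older argument in \cite[Lemma 5.6]{TW}.

\begin{lemma}\label{lem:replace}
Let $F,F'$ belong to the sum of the Wiener chaoses of order at most four, with $\|F\|_{L^2(\P)}\lea1$ and $\|F-F'\|_{L^2(\P)}\lea g$. Let $\Omega,\Omega'$ be events such that
\begin{enumerate}
\item $\P(\Omega^c)\le\exp(-g^{-1})$, and $\log\E[e^{(1+\eps)F}\1_\Omega]\lea1$ for some $\eps\in(0,1]$ with $\eps^{-1}\lea1$;
\item $\P((\Omega')^c)$ is negligible, and $F'\le2g^{-1/10}$ on $\Omega'$.
\end{enumerate}
Then $\E[e^F\1_\Omega]=(1+o(1))\,\E[e^{F'}\1_{\Omega'}]$, and this quantity is at least $\exp(-g^{-o(1)})$.
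\end{lemma}

\begin{proof}
The event $\Omega\cap\{F\ge-2\|F\|_{L^2(\P)}\}$ has probability at least $\frac12$, which gives the lower bound. Let $\mathcal G=\Omega\cap\{|F-F'|\le g^{1/10}\}$. By \eqref{hyper}, $\P(\mathcal G^c)\le\exp(-g^{-1/5})$.

On $\mathcal G\cap\Omega'$ the two integrands agree up to a factor $1+o(1)$. By H\"older's inequality, the complement of this event contributes at most
\[
\exp(g^{-o(1)})\,\P\big((\mathcal G\cap\Omega')^c\big)^{\eps/2}
\]
to the first expectation. It contributes at most $\exp(2g^{-1/10})\P(\mathcal G^c)$ to the second. Both terms are negligible, so the lower bound allows us to discard them.
\end{proof}

We can now show that the kink decouples from the interaction in the bulk.

\begin{lemma}\label{lem:decouple}
On a long torus, $J_-=(1+o(1))\,J_+\,\E e^X$, and $J_\pm\ge\exp(-g^{-o(1)})$.
\end{lemma}

\begin{proof}
Let $\psi'_a=(k\1_{\{|z|\le\ell\}})*\xi_a$. We take its Wick powers with respect to its own covariance. On $O=\{3\ell<x<L-3\ell\}$ we have $\psi'_+=\psi'_-$ and $q=1$. Define
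\[
R'=\frac g2\int_O\wick{(\psi'_+)^3},\qquad X'=\frac12\jb{w,\wick{(\psi_-')^2}}-\frac12\zeta(\psi_-')^2 .
\]
The variable $R'$ depends only on $\xi$ in $\{2\ell<x<L-2\ell\}$, and $X'$ only on $\xi$ in the rest of $\Lambda$. So they are independent.

By \eqref{var}, the quartic term of $R_a$ has $L^2(\P)$ norm $\les g^2|\Lambda|^{1/2}$. The part of the cubic term outside $O$ has norm $\les g(\ell T)^{1/2}$. Together with \eqref{qprop} and \eqref{range}, this gives
\[
\|R_+-R'\|_{L^2(\P)}+\|R_--R'\|_{L^2(\P)}+\|X-X'\|_{L^2(\P)}\lea g .
\]
Let $\Omega_R=\{|R'|\le g^{-1/10}\}$ and $\Omega_X=\{|X'|\le g^{-1/10}\}$. By \eqref{hyper}, their complements have negligible probability.

We apply Lemma \ref{lem:replace} three times, with $\eps=c_1T^{-2}/3$, and obtain
\begin{align*}
J_+&=(1+o(1))\,\E[e^{-R'}\1_{\Omega_R}],\\
\E e^X&=(1+o(1))\,\E[e^{X'}\1_{\Omega_X}],\\
J_-&=(1+o(1))\,\E[e^{X'-R'}\1_{\Omega_X\cap\Omega_R}].
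\end{align*}
Hypothesis (1) follows from \eqref{Omega} and Lemmas \ref{lem:weak} and \ref{lem:det}. In the third case we first use H\"older's inequality, which leads to $\alpha=(1+\eps)^2$ and $\beta=(1+\eps)^2/\eps$. By independence, the third expectation is the product of the first two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
By \eqref{small}, the factors $Z^0_{a+}$ tend to $1$.

In case (i), \eqref{RL2} gives $\|R_+\|_{L^2(\P)}\lea g$. By Lemma \ref{lem:weak} we may apply Lemma \ref{lem:replace} with $F=-R_+$ and $F'=0$, so $J_+\to1$. Then $Z_{++}\to2$ by Lemma \ref{lem:reduce}. By Lemma \ref{lem:stab} (1), Proposition \ref{prop:upper} applies to the set of all antiperiodic fields with $I=T/2$. Hence $Z_{-+}\to0$.

In case (ii), Lemmas \ref{lem:reduce} and \ref{lem:decouple} give
\[
\E e^X\les e^{2T/(3g^2)}\rho(L,T)\les Lg^{-2}\,\E e^X .
\]
Lemma \ref{lem:det} completes the proof.
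\end{proof}

\section{The infinite volume limit}

From now on $L$ and $T$ are arbitrary. The only inputs are \eqref{sym}, the positivity of $Z_{ab}$, and Theorems \ref{thm:trace} and \ref{thm:thin}.

Let $H$ be a self-adjoint operator with trace class semigroup and lowest eigenvalue $E$. We measure the weight of its excited states by
\[
\theta_H(T)=\log\Tr e^{-T(H-E)}.
\]
This function is nonnegative and nonincreasing, and therefore
\begin{equation}\label{pur}
\theta_H(T)\le2\log\Tr e^{-TH}-\log\Tr e^{-2TH}\le2\theta_H(T).
\end{equation}
Applying $\sum x_n^s\le(\sum x_n)^s$ to the excited states gives
\begin{equation}\label{square}
\theta_H(sT)\le(2\theta_H(T))^s\qquad\text{if $s\ge1$ and $\theta_H(T)\le1$}.
\end{equation}

The operator $H_+(L)$ has two almost degenerate ground states, so we pass to a combination of partition functions that has only one. Let $H_a^{\rm e}(L)$ and $H_a^{\rm o}(L)$ be the restrictions of $H_a(L)$ to the even and odd subspaces of $\cP$. Put $\widetilde H(L)=H_+^{\rm e}(L)\oplus H_-^{\rm e}(L)$ and $\theta(L,T)=\theta_{\widetilde H(L)}(T)$. Then
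\[
\widetilde Z(L,T):=\Tr e^{-T\widetilde H(L)}=\frac12\sum_{a,b}Z_{ab}(L,T)=\widetilde Z(T,L).
\]

Theorem \ref{thm:trace} gives $Z_{a-}\le Z_{a+}$, and by \eqref{sym} also $Z_{-b}\le Z_{+b}$. Hence
\begin{equation}\label{sandwich}
\tfrac12Z_{++}(L,T)\le\Tr e^{-TH_+^{\rm e}(L)}\le\widetilde Z(L,T)\le2Z_{++}(L,T).
\end{equation}
Letting $T\to\infty$, we see that $H_+^{\rm e}(L)$ and $\widetilde H(L)$ both have lowest eigenvalue $E_+(L)$. It follows that $\widetilde Z\ge e^{-TE_+(L)}+\frac12Z_{-+}$, and so
\begin{equation}\label{rhotheta}
\rho(L,T)\le2\big(e^{\theta(L,T)}-1\big).
\end{equation}

The next lemma propagates Theorem \ref{thm:thin} (i) to all scales.

\begin{lemma}\label{lem:doubling}
For small $g$ and all $L\ge T\ge\ell$,
\[
\theta(L,T)\le\frac{L}{90T}\,e^{-T/\ell}.
\]
\end{lemma}

\begin{proof}
Write $z(L,T)=\log\widetilde Z(L,T)=\theta(L,T)-TE_+(L)$. By \eqref{pur} and the symmetry of $z$, for all $L,s>0$,
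\[
\theta(L,s)\le2z(s,L)-z(2s,L)\le2\theta(s,L)+L\big(E_+(2s)-2E_+(s)\big).
\]
The identity $z(2s,s)=z(s,2s)$ gives $s\big(E_+(2s)-2E_+(s)\big)\le\theta(2s,s)$. Therefore
\begin{equation}\label{cross}
\theta(L,s)\le2\theta(s,s)+\frac Ls\,\theta(2s,s)\qquad(L\ge s).
\end{equation}

Let $\ell_j=2^j\ell$ and $m_j=\max\{\theta(\ell_j,\ell_j),\theta(2\ell_j,\ell_j)\}$. By Theorem \ref{thm:thin} (i), \eqref{sym} and $Z_{--}\le Z_{-+}$, we have $z(L,T)\to0$ for $L,T\in\{\ell,2\ell\}$. So \eqref{pur} gives $144m_0\le e^{-4}$ for small $g$.

By \eqref{cross}, both $\theta(2\ell_j,\ell_j)$ and $\theta(4\ell_j,\ell_j)$ are at most $6m_j$. As long as $6m_j\le1$, \eqref{square} then yields $m_{j+1}\le(12m_j)^2$. By induction,
\[
144m_j\le\exp(-4\cdot2^j).
\]
Given $L\ge T\ge\ell$, choose $j$ with $\ell_j\le T<2\ell_j$. Using \eqref{cross} once more,
\[
\theta(L,T)\le\theta(L,\ell_j)\le\frac{4L}Tm_j\le\frac L{36T}e^{-2T/\ell}\le\frac L{90T}e^{-T/\ell}.\qedhere
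\]
\end{proof}

We now prove \eqref{twoways}. Put
\[
G_L(T)=\Tr e^{-T(H_-(L)-E_+(L))}.
\]
We call the pair $(L,T)$ \emph{matched} if $T\ge\ell^2$ and $8\ell Tg^{-2}\le L\le e^{T/\ell}$.

\begin{lemma}\label{lem:match}
The following statements hold for small $g$.
\begin{enumerate}
\item If $\ell\le T\le L\le e^{T/\ell}$, then $\rho(L,T)\le G_L(T)\le3\rho(L,T)$.
\item If $(L,T)$ is matched, and one of the numbers $G_L(T)$ and $L\gamma(T)$ belongs to $[e^{-4T/g^2},\frac12]$, then $G_L(T)\sim L\gamma(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{sandwich}, the ratio $G_L(T)/\rho(L,T)=e^{TE_+(L)}Z_{++}(L,T)$ lies between $1$ and $2e^{\theta(L,T)}$. So (1) follows from Lemma \ref{lem:doubling}.

For (2) we work on the circle of length $T$. Let $Z^{\rm e}(s)$ and $Z^{\rm o}(s)$ be the traces of $e^{-sH_+^{\rm e}(T)}$ and $e^{-sH_+^{\rm o}(T)}$, and let $\theta^{\rm e},\theta^{\rm o}$ be the corresponding functions $\theta_H$. By Theorem \ref{thm:trace} and \eqref{sym},
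\begin{equation}\label{eo}
\log\frac{1+\rho(s,T)}{1-\rho(s,T)}=\log\frac{Z^{\rm e}(s)}{Z^{\rm o}(s)}=s\gamma(T)+\theta^{\rm e}(s)-\theta^{\rm o}(s).
\end{equation}
Let $\eta=e^{-T/\ell}/90$. Lemma \ref{lem:doubling} and \eqref{rhotheta} give $\theta^{\rm e}(T)\le\theta(T,T)\le\eta$ and $\rho(2T,T)\le8\eta$. By \eqref{pur} and \eqref{eo},
\[
\theta^{\rm o}(T)\le2\log Z^{\rm e}(T)-\log Z^{\rm e}(2T)+\log\frac{1+8\eta}{1-8\eta}\le26\eta .
\]
Thus \eqref{square} shows that $\theta^{\rm e}(L)$ and $\theta^{\rm o}(L)$ lie in $[0,e^{-L/\ell}]$. Taking $s=L$ in \eqref{eo}, we obtain
\[
\Big|\log\frac{1+\rho(L,T)}{1-\rho(L,T)}-L\gamma(T)\Big|\le e^{-L/\ell}\le e^{-8T/g^2}.
\]
In view of (1), either hypothesis in (2) now implies that $\rho(L,T)\le\frac12$ and $\rho(L,T)\sim L\gamma(T)$. Another application of (1) proves the claim.
\end{proof}

The last proposition shows that the tunnelling rate on a short circle changes very little when the circle is doubled any number of times.

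\begin{proposition}\label{prop:iterate}
Along a sequence $g\to0$, let $\ell^2\le T_0\le g^{-o(1)}$ and $T_j=2^jT_0$. For small $g$, the numbers $u_j=-T_j^{-1}\log\gamma(T_j)$ belong to $[1,g^{-2}]$ and converge to a limit $u_\infty$, and
\[
|u_\infty-M_*(g)|\les\frac{\log(1/g)}{T_0}.
\]
\end{proposition}

\begin{proof}
Let $L_j=8\ell T_jg^{-2}$ and $\eps_j=T_j^{-1}\log L_j$. Then
\[
\sum_{j\ge0}\eps_j\les\eps_0\sim\frac{\log(1/g)}{T_0}=o(1).
\]
Since $T_0/\ell\ge\log^2(1/g)$, for small $g$ the pair $(L_j,T_i)$ is matched whenever $0\le j-i\le2$.

The tori $(L_0,T_0)$ and $(L_1,T_1)$ are long. Theorem \ref{thm:thin} (ii) and Lemma \ref{lem:match} therefore give
\begin{equation}\label{start}
u_0=M_*(g)+O(\eps_0),\qquad u_1=M_*(g)+O(\eps_0).
\end{equation}

Let $j\ge1$, suppose that $u_0,\dots,u_j\in[1,g^{-2}]$, and put $L=L_{j+1}$. For $i=j-1$ and $i=j$,
\[
e^{-T_i/g^2}\le L\gamma(T_i)\le e^{T_i/\ell-T_i}.
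\]
So $G_L(T_i)\sim Le^{-T_iu_i}$ by Lemma \ref{lem:match}, and in particular $G_L(T_i)\le\frac12$. The function $G_L$ is the trace of a semigroup, and $T_j=\frac23T_{j-1}+\frac13T_{j+1}$. H\"older's inequality and $\sum x_n^2\le(\sum x_n)^2$ give
\begin{equation}\label{convex}
\frac{G_L(T_j)^3}{G_L(T_{j-1})^2}\le G_L(T_{j+1})\le G_L(T_j)^2 .
\end{equation}
Hence $G_L(T_{j+1})\in[e^{-4T_{j+1}/g^2},\frac12]$, and Lemma \ref{lem:match} shows that $G_L(T_{j+1})\sim L\gamma(T_{j+1})$ as well. Taking logarithms in \eqref{convex} and dividing by $T_{j+1}$, we obtain
\[
-C\eps_j\le u_{j+1}-u_j\le\tfrac12(u_j-u_{j-1})+C\eps_j .
\]
Thus $|u_{j+1}-u_j|\le\frac12|u_j-u_{j-1}|+C\eps_j$. Summing these inequalities gives
\[
\sum_{i=0}^j|u_{i+1}-u_i|\le2|u_1-u_0|+2C\sum_{i\ge1}\eps_i\les\eps_0,
\]
uniformly in $j$. By \eqref{start}, $u_{j+1}=M_*(g)+O(\eps_0)\in[1,g^{-2}]$. This closes the induction, and the same bound proves convergence.
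\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $T_0$ as in Proposition \ref{prop:iterate}, for instance $T_0=\ell^2$. Fix a small $g$, let $L\to\infty$, and choose $j$ with $T_j\le\sqrt L<T_{j+1}$. For large $L$, the pairs $(L,T_{j-1})$ and $(L,T_j)$ are matched. By Lemma \ref{lem:match} and Proposition \ref{prop:iterate},
\[
G_L(T_i)=\exp\big(-T_i(u_\infty+o(1))\big),\qquad i=j-1,\ j .
\]
Let $M_L=E_-(L)-E_+(L)$. By the definition of $G_L$,
\begin{equation}\label{ML}
e^{-TM_L}\le G_L(T)\le e^{-(T-s)M_L}G_L(s)\qquad(0<s\le T).
\end{equation}
Take $T=T_j$ and $s=T_{j-1}$. The first inequality gives $M_L\ge u_\infty-o(1)$, and the second gives $M_L\le u_\infty+o(1)$. So $M(g)$ exists and equals $u_\infty$. In particular, $u_\infty$ does not depend on the choice of $T_0$.

Next take $s=T_j$ in \eqref{ML}. If $T/\sqrt L\to\infty$, we obtain
\[
G_L(T)=\exp\big(-T(M(g)+o(1))\big).
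\]
With $T=L$, Lemma \ref{lem:match} (1) gives (ii). With $L=8\ell Tg^{-2}$ and $T\to\infty$, Lemma \ref{lem:match} (2) gives (iii).

It remains to prove the error bound in (i). If it failed for all $c$ and $g_0$, there would be a sequence $g_n\to0$ with $|M(g_n)-M_*(g_n)|>g_n^{1/n}$. Along this sequence we may take $T_0=\ell^2g_n^{-1/n}$ in Proposition \ref{prop:iterate}. This gives
\[
|M(g_n)-M_*(g_n)|\les g_n^{1/n}\log^{-3}(1/g_n),
\]
a contradiction.
\end{proof}

\appendix

\section{The Bou\'e--Dupuis formula}

Let $Y$ be a centred Gaussian variable in a separable Banach space, with Cameron--Martin space $\mathcal H$. Let $(Y_s)_{0\le s\le1}$ be a Brownian motion with $Y_1=Y$. The Bou\'e--Dupuis formula \cite{BD}, in the version of \cite[Theorem 3.2]{Zh}, states that for bounded Borel $F$,
\[
\log\E\,e^{F(Y)}=\sup_v\E\Big[F\Big(Y+\int_0^1v_s\,ds\Big)-\frac12\int_0^1\|v_s\|_{\mathcal H}^2\,ds\Big].
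\]
The supremum is over square integrable, progressively measurable processes with values in $\mathcal H$.

\begin{proposition}\label{prop:BD}
Let $F$ and $\Gamma$ be nonnegative Borel functions. Suppose that almost surely
\[
F(Y+h)-\tfrac12\|h\|_{\mathcal H}^2\le\Gamma(Y)\qquad\text{for all }h\in\mathcal H.
\]
Then $\log\E\,e^{F(Y)}\le\E\,\Gamma(Y)$.
\end{proposition}

\begin{proof}
Apply the formula to $\min(F,n)$, use $\|\int_0^1v_s\,ds\|_{\mathcal H}^2\le\int_0^1\|v_s\|_{\mathcal H}^2\,ds$, and let $n\to\infty$.
\end{proof}

\section{Estimates for the Gaussian free field}

Let $F$ belong to the sum of the Wiener chaoses of order at most four. Hypercontractivity \cite[Theorem I.22]{Si} gives $\|F\|_{L^r(\P)}\les r^2\|F\|_{L^2(\P)}$ for $r\ge2$, and hence
\begin{equation}\label{hyper}
\P\big(|F|>\lambda\|F\|_{L^2(\P)}\big)\les\exp(-c\lambda^{1/2}).
\end{equation}

\begin{proposition}\label{prop:GFF}
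Let $Y$ be as in Section 2.1, and fix $r<\infty$. Then $\E\,\cN^r\lea1$. If $Y=(1-\Pi)\phi$ and $\Xi=\nabla\Delta^{-1}Y$, then $\E\|\Xi\|_\infty^r\lea g^{-r/2}$.
\end{proposition}

\begin{proof}
We regard all fields as periodic on the torus with sides $2L$ and $T$. The embedding constants below are uniform, because both sides are at least $1$.

The covariance of $Y$ at distance $d$ is $O(1+\log_+(1/d))$, and its Wick constant differs from that of $\cC$ by $O(1)$. So, for $n\le4$, the $j$-th Littlewood--Paley block of $\wick{Y^n}$ has pointwise second moment $\les(2+j)^4$. For $r\ge8$, hypercontractivity and the embedding $B^{-1/4}_{r,r}\subset B^{-1/2}_{\infty,\infty}$ give
\[
\E\|\wick{Y^n}\|^r_{B^{-1/2}_{\infty,\infty}}\le C_r|\Lambda|.
\]
By duality and the inequality $\|f\|_{B^{1/2}_{1,1}}\les\|f\|_1^{1/2}\|f\|_{W^{1,1}}^{1/2}$, we obtain $\|\cN\|_{L^r(\P)}\le C_r|\Lambda|^{1/r}$. Since $r$ can be arbitrarily large and $|\Lambda|\le g^{-3}$, the first claim follows.

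For the second, we sum over the frequencies $\kappa$ of the torus:
\[
\E\big|(1-\Delta)^{1/4}\Xi(z)\big|^2=\frac1{LT}\sum_{|\kappa|>g}\frac1{|\kappa|^2(1+|\kappa|^2)^{1/2}}\les g^{-1}+T^2 .
\]
The two terms bound the contributions of $\kappa_2=0$ and $\kappa_2\ne0$ respectively. For $r>4$, Sobolev's embedding gives $\E\|\Xi\|_\infty^r\le C_r|\Lambda|g^{-r/2}$, and we conclude as before.
\end{proof}

\begin{proposition}
Let $\psi_a$ and $\psi'_a$ be as in Section 4. For $1\le n\le4$ and every measurable $f$ on $\Lambda$ with $|f|\les1$,
\begin{gather}
\|\jb{f,\wick{\psi_a^n}}\|_{L^2(\P)}\les\|f\|_2+O(g^\infty),\label{var}\\
\|\jb{f,\wick{\psi_a^n}-\wick{(\psi_a')^n}}\|_{L^2(\P)}=O(g^\infty).\label{range}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{small}, we may order the powers of $\psi_a$ with respect to its own covariance, at a cost $O(g^\infty)$. Write $\psi_a(z)=\jb{k_z,\xi}$ and $\psi'_a(z)=\jb{k'_z,\xi}$. The two pairings are then the multiple Wiener integrals of
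\[
\int_\Lambda f(z)\,k_z^{\otimes n}\,dz\qquad\text{and}\qquad\int_\Lambda f(z)\,(k'_z)^{\otimes n}\,dz .
\]
Both $|k_z|$ and $|k'_z|$ are bounded by the periodisation of $k(z-\cdot)$. So the scalar product of two such kernels, at points $z$ and $z'$, is at most $\cC_{++}(z-z')$ in absolute value. Since $\|\cC_{++}\|_n\les1$, Young's inequality gives \eqref{var}.

Next, $\|k_z-k'_z\|_2=O(g^\infty)$ uniformly in $z$. Write $k_z^{\otimes n}-(k'_z)^{\otimes n}$ as a sum of $n$ tensor products, each containing one factor $k_z-k_z'$. After integration against $f$, each has square norm at most
\[
O(g^\infty)\iint_{\Lambda\times\Lambda}\cC_{++}(z-z')^{n-1}\,dz\,dz'=O(g^\infty).
\]
This proves \eqref{range}.
\end{proof}

\end{document}
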